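# Square-Root Flattening of the Discrete Density of States

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the difference between the exact number of states (NOS) of a particle in a $D$-dimensional box and its Weyl approximation. For large $D$ and almost every choice of side lengths, the difference at energy $E$ is $O(E^{(D-1)/4+\delta/2})$ with $\delta=O(D^{-1/8})$. This lowers Jarník's exponent $D/4$ and approaches the best possible exponent $(D-1)/4$. We also show that the discrete density of states flattens in every energy window expected to hold at least $N^{2\delta}$ states, where $N$ is the number of states below the window.

## I. Introduction

The density of states (DOS) replaces a sum over quantum states by an integral over energy. In a confined system the spectrum is discrete, so this replacement has an error. For a particle in a box, Aydin and Sisman [1] defined an exact discrete DOS (DDOS) and compared it with the continuum and Weyl forms (CDOS and WDOS). Their computations, in up to three dimensions, show that the large fluctuations of DDOS nearly cancel under summation. They also show that the Weyl number of states (WNOS) is much closer to the exact one (DNOS) than the continuum one (CNOS) is. They give no bound for this cancellation.

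Bounding it is a lattice point problem for ellipsoids. For $D\ge5$ the remainder is always $O(E^{D/2-1})$, which is sharp for the cube [2]. Typical boxes behave much better. In 1928 Jarník [3] obtained $O(E^{D/4+\epsilon})$ for almost every diagonal form with $D\ge4$, and Schmidt [4] obtained the same exponent for almost every lattice. Landau [5] showed that the remainder is never $o(E^{(D-1)/4})$.

The exponent $(D-1)/4$ is conjectured to be the true one for generic forms [6], including generic diagonal forms [7]. Mean-square bounds of this size are known for boxes with $D=2,3$ [8] and for sheared lattices [9], but they do not control all energies of one box. To our knowledge, no published result lowers Jarník's exponent for $D\geq4$.

This Letter closes the gap between the two exponents up to an amount that tends to zero with $1/D$. It also proves the corresponding estimate in short energy windows.

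The starting point is Jarník's integral of theta functions, which we view as functions on a homogeneous space, as in [10]. The main new step is a bound on how often a product of dilated theta functions can have a large mean. Its proof is a quantitative use of Ratner's shearing mechanism [11]. Effective equidistribution in products of $\mathrm{SL}_2$, for which a proof is sketched in [12], is closely related but is not used. For short theta sums we sort tuples of lattice points by rank, in the spirit of [13].

## II. Discrete and Weyl NOS functions for a particle in a box

Let $\alpha_1,\dots,\alpha_D$ be the confinement parameters of [1], which are inversely proportional to the side lengths. Put $a_j=\alpha_j^2$ and write $E$ for the dimensionless energy. Then
$$\mathit{DNOS}(E)=\#\Big\{k\in\mathbb Z_{\ge1}^D:\ \sum_j a_jk_j^2<E\Big\}.\tag{1}$$
DDOS at a level is its degeneracy divided by the distance to the next level. The Weyl expressions of [1] take the general form
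$$\mathit{WNOS}(E)=2^{-D}\sum_{J\subset\{1,\dots,D\}}(-1)^{D-|J|}V_J(E),\qquad V_J(E)=\frac{(\pi E)^{|J|/2}}{\Gamma(1+|J|/2)\prod_{j\in J}\alpha_j}.\tag{2}$$
CNOS is the term with $|J|=D$. WDOS and CDOS are the derivatives of WNOS and CNOS.

Let $P_J(E)=\#\{k\in\mathbb Z^J:\sum_{j\in J}a_jk_j^2<E\}-V_J(E)$. Inclusion and exclusion give
$$\mathcal R(E):=\mathit{DNOS}(E)-\mathit{WNOS}(E)=2^{-D}\sum_J(-1)^{D-|J|}P_J(E).\tag{3}$$

**Theorem.** *There is an absolute constant $C$ with the following property. Let $0<\delta\le1/4$ and $D\ge C\delta^{-8}$. For Lebesgue-almost every $(\alpha_1,\dots,\alpha_D)$ and all $E\ge1$,*
$$|\mathcal R(E)|\ll E^{(D-1)/4+\delta/2}.\tag{4}$$
*Moreover, for all $E^{1-D/2}\le\Delta\le E^{1/2}$,*
$$|\mathcal R(E+\Delta)-\mathcal R(E)|\ll\big(\Delta E^{D/2-1}\big)^{1/2}(E/\Delta)^{\delta}.\tag{5}$$
*The implied constants depend only on the box and on $\delta$.*

Here $f\ll g$ means $f=O(g)$, and $f\asymp g$ means $f\ll g\ll f$.

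## III. Derivation of the error bounds

### A. Theta integrals

Let $\theta(z)=\sum_{k\in\mathbb Z}e^{i\pi k^2z}$. Fix $A_0\ge2$ and put $\mathcal I=[1/A_0,A_0]$. Let $b,b_1,\dots,b_d$ be independent and uniform on $\mathcal I$, with expectation $\mathbb E$. Implied constants and small constants $c>0$ may depend on $A_0$, $\delta$ and the integers $d,m,s$. The constants $C,C_0,C_1,\kappa$, and implied constants in exponents, are absolute.

A *block* consists of numbers $M,U\ge1$, an interval $\mathcal U$ of numbers $u\asymp U$, and a measurable function $v(u)\asymp M^{-2}$. Put
$$X=M^2U,\qquad w=u+iv(u),\qquad\vartheta(b,u)=M^{-1/2}\theta(bw).$$

Choose a smooth $\psi\ge1_{\mathcal I}$ with compact support in $(0,\infty)$. For $\operatorname{Im}\zeta\ge0$, integration by parts gives
$$\int\psi(b)e^{i\pi b\zeta}\,db\ll e^{-c\operatorname{Im}\zeta}(1+|\operatorname{Re}\zeta|)^{-2}.\tag{6}$$
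Expanding the square and using (6), we obtain
$$\mathbb E|\vartheta(b,u)|^2\ll M^{-1}\sum_{k,k'}\frac{e^{-c(k^2+k'^2)/M^2}}{(1+|k^2-k'^2|)^2}\ll1.\tag{7}$$

The central estimate is the following.

**Proposition.** *Let $m\ge2$ be even, $d\ge Cm^7$ and $M^d\ge U$. Let $\mathcal H$ be a set of $O(X^2)$ measurable functions on $\mathcal U$, each bounded by $1$. Then*
$$\mathbb E\max_{h_0\in\mathcal H}\Big|\frac1U\int_{\mathcal U}h_0(u)\prod_{j=1}^d\vartheta(b_j,u)\,du\Big|\ll X^{-1/2+5/m}.\tag{8}$$

Sections B–E prove this for $M\ge X^{1/m^2}$, and Section F treats smaller $M$. Section G deduces the Theorem.

### B. Horocycle orbits

Let $G$ be the connected double cover of $\mathrm{SL}_2(\mathbb R)$. Let $n(t)$ and $g(y)$ be the one-parameter subgroups lifting $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and $\operatorname{diag}(y^{1/2},y^{-1/2})$. They satisfy $g(y)n(t)=n(yt)g(y)$.

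The transformation law of $\theta$ provides a finite-index subgroup $\Gamma$ of the preimage of $\mathrm{SL}_2(\mathbb Z)$, and a smooth function $\Theta$ on $Y=\Gamma\backslash G$, such that
$$\Theta(\Gamma n(t)g(y))=y^{1/4}\theta(t+iy).$$
The nontrivial element of the kernel of $G\to\mathrm{SL}_2(\mathbb R)$ changes the sign of $\Theta$.

Give $Y$ its invariant probability measure $\mu$ and the metric induced by a left-invariant Riemannian metric on $G$. Let $\operatorname{ht}(x)$ be the imaginary part of the image of $x$ in the standard modular fundamental domain. Then $\log\operatorname{ht}$ is Lipschitz, and $\Theta$ and its first derivatives are $O(\operatorname{ht})$.

Write $\|\varphi\|$ for the supremum of $|\varphi|$ plus its Lipschitz constant. Right translation by $n(t)$ multiplies this norm by $O(1+t^2)$, and right translation by $g(y)$ multiplies it by $O(y+1/y)$.

We use three standard facts, valid for some absolute $0<\kappa\le1/2$.

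* **(F1)** $\mu(\operatorname{ht}>H)\ll1/H$, and the injectivity radius at $x$ is $\gg1/\operatorname{ht}(x)$.
* **(F2)** $\int\varphi(xn(t))\varphi'(x)\,d\mu=\int\varphi\,d\mu\int\varphi'\,d\mu+O\big((1+|t|)^{-\kappa}\|\varphi\|\|\varphi'\|\big)$.
* **(F3)** For an interval $J$ and $y\ll1$, the mean of $\varphi(\Gamma n(t)g(y))$ over $t\in J$ is $\int\varphi\,d\mu+O\big(y^\kappa(1+|J|^{-1})\|\varphi\|\big)$.

The last two are the usual consequences of the spectral gap for a lattice: decay of matrix coefficients, and equidistribution of expanding horocycles [14,15]. Convolution with an approximate identity gives the versions for Lipschitz functions.

For $u\in\mathcal U$ define
$$x_u(b)=\Gamma n(bu)g(u/X)=\Gamma g(u/X)n(bX).$$
All these orbits move with the same speed $X$. For $\mathbf u\in\mathcal U^s$ put $x_{\mathbf u}=(x_{u_1},\dots,x_{u_s})$.

Fix an interval $I\subset\mathcal I$ with $|I|\le1$, and let $\langle\cdot\rangle_I$ denote the mean over $b\in I$. Call $\mathbf u$ *$P$-equidistributed* if
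$$\Big|\langle\Psi(x_{\mathbf u})\rangle_I-\int\Psi\,d\mu^s\Big|\le\|\Psi\|/P$$
for every bounded Lipschitz function $\Psi$ on $Y^s$.

### C. Few orbits correlate with a given function

**Lemma 1.** *Let $Q$ be sufficiently large, $P\ge Q^{C_0s^2}$ and $M|I|\ge P$. Let $\Phi=\varphi_1\otimes\dots\otimes\varphi_s$, where $\|\varphi_i\|\le1$ and $\int\varphi_i\,d\mu=0$. Let $h$ be measurable on $I$ with $|h|\le1$. Then the $P$-equidistributed $\mathbf u$ satisfying*
$$|\langle h\,\Phi(x_{\mathbf u})\rangle_I|\ge1/Q$$
*form a set of measure $\ll P\big(P/(M^2|I|)\big)^s$.*

The idea is that among many such orbits, most are close to many others at any given time. Shearing makes nearby orbits look like time shifts of one another. Mixing makes these shifts nearly orthogonal, so they cannot all correlate with $h$.

*Proof.* Set
$$\epsilon=Q^{-14},\quad\Sigma=Q^{14+3/\kappa},\quad W=\Sigma^{(2s+6)/\kappa},\quad r=W^{-3},\quad\Lambda=\Sigma/r,\quad K=\lceil Q^3r^{-3s}\rceil.$$
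For large $C_0$, each of $W^2,\Lambda,K$ is at most $P/Q^3$.

If the conclusion fails, the set contains points $\mathbf u_1,\dots,\mathbf u_K$ at mutual distances at least $P/(M^2|I|)$ in the maximum norm. Use the time $\tau=bX$. It ranges over $\mathcal T=XI$, an interval of length $Z\ge M^2|I|\ge P$. Put
$$x_\nu(\tau)=x_{\mathbf u_\nu}(\tau/X),\qquad\tilde x_\nu(\tau)=x_\nu(\tau)g(\Lambda),$$
where $G$ acts diagonally on $Y^s$. Then $\tilde x_\nu(\tau+\Lambda p)=\tilde x_\nu(\tau)n(p)$. Let $\operatorname{Av}$ denote the mean over $\nu\le K$ and $\tau\in\mathcal T$.

*Step 1: time shifts are nearly orthogonal.* For $\sigma\in\mathbb R^s$ let $n(\sigma)$ act coordinatewise, and define
$$c(x,\sigma)=\frac1W\int_0^W\Phi(xn(t))\,\overline{\Phi(xn(t)n(\sigma))}\,dt,\qquad\mathcal D(x)=\sup_{\epsilon\Sigma\le|\sigma|\le\Sigma}|c(x,\sigma)|.$$
By (F2), the $\mu^s$-mean of $c(\cdot,\sigma)$ is $O((\epsilon\Sigma)^{-\kappa})=O(Q^{-3})$ in this range of $\sigma$.

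The function $\Phi\cdot\overline{\Phi(\cdot\,n(\sigma))}$ is a tensor product of factors bounded by $1$ and of norm $O(\Sigma^2)$. Applying (F2) to each factor shows that $c(\cdot,\sigma)$ has variance $O(\Sigma^4W^{-\kappa})$.

Also, $c$ is $O(1)$-Lipschitz in $\sigma$. A net of spacing $Q^{-3}$ therefore gives
$$\int\mathcal D\,d\mu^s\ll Q^{-3}+\big((\Sigma Q^3)^s\Sigma^4W^{-\kappa}\big)^{1/2}\ll Q^{-3}.$$
Since $\|\mathcal D\|\ll W^2$, equidistribution yields
$$\operatorname{Av}\mathcal D(x_\nu(\tau))\ll Q^{-3}.\tag{9}$$

*Step 2: neighbours.* Let $Y_0\subset Y^s$ be the set where all heights are at most $Q^2$. By (F1) and equidistribution, the proportion of pairs $(\nu,\tau)$ with $\tilde x_\nu(\tau)\notin Y_0$ is $O(Q^{-2}+\Lambda/P)=O(Q^{-2})$. We omit these pairs from the averages below.

Write $\xi\in\mathfrak{sl}_2^s$ as $(\xi^+,\xi^0,\xi^-)$, with $i$th component $\left(\begin{smallmatrix}\xi_i^0&\xi_i^+\\ \xi_i^-&-\xi_i^0\end{smallmatrix}\right)$, and use the maximum norm.

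Partition $Y_0$ into the Voronoi cells of a maximal $cr$-separated set. The injectivity radius on $Y_0$ is much larger than $r$. Hence there are $O(r^{-3s})$ cells, and any ball of radius $O(r)$ meets $O(1)$ of them. For small $c$, two points of one cell differ by right multiplication by $\exp\xi$ with $|\xi|\le r$.

For each pair $(\nu,\tau)$ define three counts.

* $N$ is the number of $\nu'$ with $\tilde x_{\nu'}(\tau)$ in the cell of $\tilde x_\nu(\tau)$.
* $N^+$ is the number of *neighbours*: those $\nu'$ with $\tilde x_{\nu'}(\tau)=\tilde x_\nu(\tau)\exp\xi$ and $|\xi|\le10r$. This $\xi$ is unique.
* $A$ is the number of *aligned* neighbours: those $\nu'\ne\nu$ with $|\xi|\le r$ and $|\xi^+|\le\epsilon r$.

Summing cell by cell gives
$$\operatorname{Av}(1/N)\ll r^{-3s}/K\le Q^{-3},\qquad\operatorname{Av}(N^+/N)\ll1.\tag{10}$$

*Step 3: aligned neighbours are rare.* Suppose that $\nu'$ is aligned with $\nu$ at time $\tau_0$, with displacement $\xi$. At time $\tau_0+\Lambda p$ this displacement has become
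$$\xi(p)=\operatorname{Ad}(n(-p))\xi=(\xi^++2p\xi^0-p^2\xi^-,\ \xi^0-p\xi^-,\ \xi^-).\tag{11}$$
Define $\ell\in[1/2,\infty]$ by $\max_i(|\xi_i^0|\ell+|\xi_i^-|\ell^2)=r$, with $\ell=\infty$ if $\xi^0=\xi^-=0$. Then $|\xi(p)|\le10r$ for $|p|\le3\ell$.

We first show that $\Lambda\ell\le Z$. Otherwise $|\xi(p)|\le10r$ throughout $\mathcal T$, and $|\xi^-|\le r\Lambda^2/Z^2$. Choose a coordinate $i$ in which the parameters $u,u'$ of the two orbits satisfy $|u-u'|\ge P/(M^2|I|)$. Put $y=\Lambda u/X$ and $y'=\Lambda u'/X$, both $\asymp\Lambda/M^2$. For one fixed $\gamma\in\mathrm{SL}_2(\mathbb Z)$ and all $b\in I$,
$$g(y)^{-1}n(-bu)\,\gamma\,n(bu')g(y')=\exp\xi_i(p),\qquad p=(bX-\tau_0)/\Lambda.$$
The lower left entry gives
$$|\gamma_{21}|\ll\Sigma M^2/Z^2\le\Sigma/P^2.$$
So $\gamma_{21}=0$ and $\gamma=\pm n(k)$. The upper right entry then gives $|k+b(u'-u)|\ll\Sigma/M^2$ on $I$. This contradicts the separation of $u$ and $u'$.

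Let $J$ be the interval with centre $\tau_0$ and radius $\Lambda\ell$. It lies in the concentric triple $3\mathcal T$, and $\nu'$ is a neighbour throughout $3J$. By the definition of $\ell$, one of the quadratic polynomials $p\mapsto\xi_i^+(\ell p)$ has a coefficient of size at least $r/2$. Its modulus is therefore at most $\epsilon r$ only on a subset of $[-1,1]$ of measure $O(\epsilon^{1/2})$. By uniqueness of the displacement, $\nu'$ is aligned on a proportion $O(\epsilon^{1/2})$ of $J$.

Now fix $\nu$, and let $\mathcal T_j$ be the set of times with $2^j\le N^+<2^{j+1}$. For each $\nu'$, use the Besicovitch covering lemma to cover its aligned times in $\mathcal T_j$ by such intervals $J$, centred in $\mathcal T_j$ and with bounded overlap.

The combined family over all $\nu'$ has overlap $O(2^j)$. To see this, take the shortest interval through a given point. Its centre lies in $3J$ for every interval $J$ through that point. All the corresponding $\nu'$ are thus neighbours at one time in $\mathcal T_j$, so there are fewer than $2^{j+1}$ of them.

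It follows that $\sum|J|\ll2^jZ$ and $\int_{\mathcal T_j}A\,d\tau\ll\epsilon^{1/2}2^jZ$. Summing over $j$ gives $\operatorname{Av}(A/N^+)\ll\epsilon^{1/2}\log K$. By (10) and the Cauchy–Schwarz inequality,
$$\operatorname{Av}\min(1,A/N)\le\operatorname{Av}\big[(A/N)^{1/2}\big]\ll(\epsilon^{1/2}\log K)^{1/2}\ll Q^{-3}.\tag{12}$$

*Step 4: the contradiction.* Put $\Phi_\nu=\Phi\circ x_\nu$ and $(f,f')_\tau=W^{-1}\int_\tau^{\tau+W}f\overline{f'}$. Regard $h$ as a function of $\tau$, extended by zero.

Suppose that $\nu'\ne\nu$ lies in the cell of $\nu$ and is not aligned. Then $\sigma=\Lambda\xi^+$ satisfies $\epsilon\Sigma<|\sigma|\le\Sigma$. The displacement from $x_\nu(\tau)$ to $x_{\nu'}(\tau)$ is $(\sigma,\xi^0,\xi^-/\Lambda)$. By (11), it remains $(\sigma,0,0)+O(rW)$ for a time $W$.

Matrices of this form have size $O(\Sigma)$ and determinant $O(1)$, so the differential of $\exp$ at them is $O(\Sigma^2)$. Hence $x_{\nu'}$ stays within $O(rW\Sigma^2)=O(1/W)$ of $x_\nu n(\sigma)$, and
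$$|(\Phi_\nu,\Phi_{\nu'})_\tau|\le\mathcal D(x_\nu(\tau))+O(1/W).$$
For the $N$ orbits in one cell, duality now gives
$$\Big(\sum_\nu|(\Phi_\nu,\bar h)_\tau|\Big)^2\le\sum_{\nu,\nu'}|(\Phi_\nu,\Phi_{\nu'})_\tau|\le N\sum_\nu e_\nu,$$
where $e_\nu=1/N+\min(1,A/N)+\mathcal D(x_\nu(\tau))+O(1/W)$.

By (9), (10) and (12), $\operatorname{Av}e_\nu\ll Q^{-3}$. Sum over cells, average over $\tau$ using Cauchy–Schwarz, and restore the omitted pairs. The assumed correlations give
$$Q^{-1}\ll W/Z+Q^{-2}+Q^{-3/2},$$
which is false for large $Q$. ∎

### D. Exceptional tuples have half dimension

**Lemma 2.** *Let $Q$ be sufficiently large, $L=Q^{C_1m^3}$, $M\ge L$ and $|I|\asymp1/Q$. Let $\varphi_1,\dots,\varphi_m$ have mean zero and norm at most $1$. Let $B$ be the set of $\mathbf u\in\mathcal U^m$ with $|\langle\prod_i\varphi_i(x_{u_i})\rangle_I|\ge1/Q$. Then every bounded $h$ on $\mathcal U$ satisfies*
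$$\int_B\prod_i|h(u_i)|\,d\mathbf u\ll\sum_{0\le j\le m/2}\|h\|_1^{\,j}\big(L\|h\|_\infty/M^2\big)^{m-j}.\tag{13}$$

*Proof.* Put $P=Q^{C_0m^2}$. By (F1) there is a nonnegative partition of unity $(\chi_l)$ on $Y$ with $P^{O(1)}$ members of norm $P^{O(1)}$. It can be chosen so that $\int\chi_0\,d\mu\ll P^{-2}$ and every other member has support of diameter at most $P^{-2}$. Let $\mathcal F$ consist of the functions $\chi_l-\int\chi_l\,d\mu$, scaled to have norm $1$.

Put $Q_1=P^{Cm}$ and $P_1=Q_1^{C_0}$. For a given $\mathbf u$, call a set $S$ of indices *independent* if
$$\Big|\Big\langle\prod_{i\in S'}f_i(x_{u_i})\Big\rangle_I\Big|\le1/Q_1$$
for all nonempty $S'\subset S$ and all $f_i\in\mathcal F$. Take $C_1$ to be a large integer. By (F3), every single $u$ is $P_1$-equidistributed, so singletons are independent. We need two further observations.

(i) *If $S$ is independent, then $\mathbf u_S$ is $P$-equidistributed.* The orbit mean of each product $\bigotimes_{i\in S}\chi_{l_i}$ differs from its integral by at most $P^{O(m)}/Q_1$. For large $C$ these differences sum to $O(P^{-2})$. The products containing $\chi_0$ have total mass $O(P^{-2})$. On the support of any other product, a function $\Psi$ is constant up to $O(P^{-2}\|\Psi\|)$. This proves (i).

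(ii) *Fix $\mathbf u_J$ with $J$ independent. The values $u_i$ for which $J\cup\{i\}$ is not independent have measure $\ll L/M^2$.* For such a value, some $f(x_{u_i})$ with $f\in\mathcal F$ has correlation above $1/Q_1$ with one of $P^{O(m)}$ functions determined by $\mathbf u_J$. Lemma 1, with $s=1$ and parameters $Q_1,P_1$, bounds the measure by $P^{O(m)}P_1^2Q/M^2\ll L/M^2$.

For $\mathbf u\in B$, choose an independent set $S$ of largest size. Then choose a maximal independent subset $J$ of its complement. Since $|J|\le|S|$, we have $|J|\le m/2$.

Fix $S$ and $J$, and integrate in three stages.

1. Given the coordinates outside $S$, apply (i) and Lemma 1 with the test function $\prod_{i\notin S}\varphi_i(x_{u_i})$. This confines $\mathbf u_S$ to a set of measure $\ll(L/M^2)^{|S|}$.
2. Given $\mathbf u_J$, observation (ii) confines each $u_i$ with $i\notin S\cup J$ to a set of measure $\ll L/M^2$.
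3. The integral over $\mathbf u_J$ contributes $\|h\|_1^{|J|}$.

Summing over $S$ and $J$ proves (13). ∎

### E. Long theta sums

We prove the Proposition for $M\ge L:=X^{1/m^2}$. By (7) we may assume that $X$ is large. Define $Q$ by $L=Q^{C_1m^3}$, and put $d_0=C_1m^6$ and $H=Q^{1/m^2}$. Then
$$Q^{d_0}=X^m,\qquad H^{d_0}=X^{1/m}.$$
We may assume $d\ge(m+1)d_0$.

We have $\vartheta(b,u)=(bM^2v)^{-1/4}\Theta(\Gamma n(bu)g(bv))$. The prefactor is a bounded function of $b$ times a bounded function of $u$, so we may drop it.

Using a smooth cutoff in $\operatorname{ht}/H$, write $\Theta=\Theta^\flat+\Theta^\sharp$, with the two parts supported in $\operatorname{ht}\le2H$ and $\operatorname{ht}\ge H$ respectively. Then $\|\Theta^\flat\|\ll H$, and the sign symmetry of $\Theta$ gives $\int\Theta^\flat\,d\mu=0$. Expand the product in (8) into $2^d$ terms.

By (F1) and (F3), the event $\operatorname{ht}\ge H$ has probability $O(1/H)$ for each $u$. With (7), this gives $\mathbb E|\Theta^\sharp|\ll H^{-1/2}$. A term with fewer than $d_0$ factors $\Theta^\flat$ therefore contributes $\ll H^{-md_0/2}=X^{-1/2}$.

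For the other terms, put $f(b,u)=\Theta^\flat(\Gamma n(bu)g(bv))$ and consider
$$F=\frac1U\int h(u)\prod_{j\le d_0}f(b_j,u)\,du$$
with an arbitrary bounded $h$. By independence,
$$\mathbb E|F|^m\le U^{-m}\int\prod_i|h(u_i)|\,|\mathcal C(\mathbf u)|^{d_0}\,d\mathbf u,\qquad\mathcal C(\mathbf u)=\mathbb E\prod_{i\le m/2}f(b,u_i)\overline{f(b,u_{i+m/2})}.$$

Now $f(b,u)=\Theta^\flat(x_u(b)g(bp_u))$ with $p_u=Xv(u)/u\asymp1$. Divide $\mathcal I$ and the range of $p_u$ into intervals of length $\asymp1/Q$. Freezing $bp_u$ on each pair of intervals changes $f$ by $O(H/Q)$. The frozen functions have mean zero and norm $O(H)$.

Consequently $|\mathcal C|\ll H^m/Q\le Q^{-1/2}$ outside a union of $O(Q^{m+1})$ sets of the kind in Lemma 2. On these sets $|\mathcal C|\ll H^m$. Hence (13) gives
$$(\mathbb E|F|^m)^{1/m}\ll X^{-1/2}\frac{\|h\|_1}U+X^{2/m}\left[\Big(\frac{\|h\|_1\|h\|_\infty}{UX}\Big)^{1/2}+\frac{\|h\|_\infty}X\right].\tag{14}$$

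In a term with at least $d_0$ factors $\Theta^\flat$, select $d_0$ of them and condition on the other $b_j$. Let $\lambda(u)$ be the product of $\max(1,|\Theta|)$ over these other indices, and put $\mathfrak m=U^{-1}\int\lambda^2\,du$. By (7), $\mathbb E\mathfrak m\ll1$.

The set $\lambda>X^{1/2}$ contributes $\ll H^{d_0}X^{-1/2}\mathfrak m$. Split the rest into $O(\log X)$ sets on which $\lambda\asymp\Lambda$. On each, let $h$ be $h_0$ times the unselected factors. Then
$$\|h\|_\infty\ll\Lambda\ll X^{1/2},\qquad\|h\|_1\ll U\mathfrak m/\Lambda,$$
so (14) is $\ll X^{-1/2+2/m}(1+\mathfrak m)$. Taking the maximum over $\mathcal H$ costs a factor $|\mathcal H|^{1/m}\ll X^{2/m}$. Averaging over the remaining $b_j$ proves (8) in this range.

### F. Short theta sums

**Lemma 3.** *For any block, even $m$, $0\le l\le d$ and bounded $h$,*
$$\Big(\mathbb E\Big|\int h(u)\prod_{j\le l}\theta(b_jw)\,du\Big|^m\Big)^{1/m}\ll M^m\big(M^l\|h\|_\infty+\|h\|_1\big).$$

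*Proof.* Majorize the law of each $b_j$ by $\psi$ and expand the moment. By (6), the term indexed by an integer $m\times l$ matrix $(k_{ij})$ is
$$\ll e^{-c\sum k_{ij}^2/M^2}\int\prod_i|h(u_i)|\prod_j\Big(1+\Big|\sum_i\pm u_ik_{ij}^2\Big|\Big)^{-2}d\mathbf u,$$
where the signs depend only on $i$.

If $(k_{ij}^2)$ has rank $q$, it has a $q\times q$ minor of modulus at least $1$. Integrating first over the corresponding $u_i$ bounds the integral by
$$O\big(\|h\|_\infty^q\|h\|_1^{m-q}\big).\tag{15}$$
The $q$ columns through this minor have total Gaussian weight $O(M^{mq})$. Given them, any other column is determined up to signs by $q$ of its entries. So the matrices of rank $q$ have total weight $O(M^{m^2+ql})$. Summing over $q$ proves the lemma. ∎

Now suppose that $M<X^{1/m^2}$ and $M^d\ge U$. Put
$$\lambda_l(u)=\prod_{j>l}\max(1,|\vartheta(b_j,u)|),$$
and let $l(u)$ be the largest $l\in\{0,\dots,d\}$ with $M^l\lambda_l^2<U$.

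Where no such $l$ exists, $\lambda_0^2\ge U$. By (7), this set contributes at most $U^{-3/2}\,\mathbb E\int\lambda_0^2\,du\ll U^{-1/2}$ to (8).

Elsewhere $l(u)<d$, and the set $\{u:l(u)=l\}$ depends only on $b_{l+1},\dots,b_d$. On it, maximality gives
$$M^{-1/2}\Lambda\le\lambda_l<\Lambda,\qquad\Lambda=(U/M^l)^{1/2}.$$
Condition on these variables, and let $h$ be $h_0\prod_{j>l}\vartheta(b_j,\cdot)$ restricted to this set. Then $\|h\|_\infty\le\Lambda$ and $\|h\|_1\le M^{1/2}\Lambda^{-1}\int\lambda_l^2\,du$.

By Lemma 3, the conditional $L^m$ norm of this part of the expression in (8) is
$$\ll M^{m+1}U^{-1/2}\Big(1+\frac1U\int\lambda_l^2\,du\Big).$$
Take the maximum over $\mathcal H$, average, and sum over $l$. The result is $\ll X^{2/m}M^{m+2}X^{-1/2}\le X^{-1/2+4/m}$. This completes the proof of the Proposition. ∎

### G. From theta integrals to the number of states

Choose an even $m\asymp1/\delta$ with $5/m\le\delta/2$. Let $d\ge Cm^7$ and $a\in\mathcal I^d$. From now on $P$ denotes $P_{\{1,\dots,d\}}$.

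Let $R$ be a large power of $2$, and let $R^2/2\le E\le8R^2$. Put $z=t+iR^{-2}$ and $\eta=R^{1-d}$. Take a smooth probability density $\rho$ supported in $[-1,1]$, and put $\tilde\rho(\zeta)=\int\rho(x)e^{i\pi\zeta x}dx$. Let $\tilde P$ be the convolution of $P$ with $\eta^{-1}\rho(\cdot/\eta)$. Laplace inversion gives
$$\tilde P(E)=\frac1\pi\operatorname{Re}\int_0^\infty\Big[\prod_j\theta(a_jz)-\prod_j(-ia_jz)^{-1/2}\Big]\tilde\rho(\eta z)\,e^{-i\pi Ez}\frac{dt}{-iz}.\tag{16}$$

For dyadic $T$, let $P_T$ be the contribution of $T\le t\le2T$, and put
$$P_T^*=\sup_E\big(|P_T|+|P_T'|/T\big).$$
Differentiating in $E$ and dividing by $T$ only inserts the factor $-i\pi z/T$, so both terms are estimated in the same way.

*The ends of the integral.* The range $t>R^d$ contributes $O(R^{-d})$ to $\tilde P$ and $\tilde P'$. This follows from $|\theta(a_jz)|\ll R$ and the rapid decay of $\tilde\rho$.

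For $t\le1$ put $b_j=1/a_j$. By Poisson summation, the bracket in (16) equals
$$\prod_j(-ia_jz)^{-1/2}\sum_{k\in\mathbb Z^d\setminus0}e^{-i\pi q_k/z},\qquad q_k=\sum_jb_jk_j^2.\tag{17}$$
This is exponentially small in $R$ for $t\le2R^{-3/2}$.

For $R^{-3/2}\le T<1$, the phase $Et+q_k\operatorname{Re}(1/z)$ has second derivative $\asymp q_k/T^3$, and $|e^{-i\pi q_k/z}|$ is monotone in $t$. Van der Corput's second derivative test gives, uniformly in $E$,
$$\frac1T\int_T^{2T}\omega(t)\,e^{-i\pi Et-i\pi q_k/z}\,dt\ll T^{1/2}e^{-c|k|^2/(RT)^2}\tag{18}$$
whenever $\omega$ has bounded supremum and variation. The normalized amplitudes in (16) have this property.

For $R^{-3/2}\le T<1/R$ it follows that $P_T^*\ll T^{(1-d)/2}e^{-c/(RT)^2}$. These bounds sum to $O(R^{(d-1)/2})$.

*The main range.* For $1/R\le T\le R^d$ we claim that
$$\int_{\mathcal I^d}P_T^*\,da\ll R^{d/2}X^{-1/2+5/m},\qquad X=R^2T.\tag{19}$$
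We use the following blocks.

* For $T\ge1$, take $b=a$, $w=z$, $M=R$ and $U=T$.
* For $T<1$, take $b_j=1/a_j$, $w=z/|z|^2$, $M=RT$ and $U=1/T$. Use the complex conjugate of (17) and change variables to $u=\operatorname{Re}w$. Here $|du/dt|\asymp T^{-2}$, and $da\asymp db$ on $\mathcal I^d$.

In both cases $M^2U=X$. The theta product contributes $O(R^{d/2})$ times an integral of the form in (8), with $h_0$ depending on $E$ but not on $b$.

Remove the bounded factor $e^{\pi E/R^2}$ and restrict $E$ to a net of spacing $1/(TX)$. The net has $O(X^2)$ points, and by (7) the expected error is $O(R^{d/2}/X)$.

If $M^d\ge U$, the Proposition applies. The subtracted term in (16) contributes $O(T^{-d/2}/X)=O(R^{d/2}/X)$, by integration by parts. This proves (19) in that case.

If $M^d<U$, then $T<1$ and $M<X^{1/m^2}$. Expand the $m$th moment of the $u$-integral of the sum over $k\ne0$, as in Lemma 3. Apart from its Gaussian weight, a matrix of rank $q$ contributes $O(U^{m-q})$ by (15). It also contributes $O(U^{m/2})$, by (18) applied to each row. The moment is therefore
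$$\ll M^{m^2}\sum_{q\le m}M^{qd}\min(U^{m/2},U^{m-q})\ll M^{m^2}(M^dU)^{m/2}.$$
Dividing the integral by $M^{d/2}U$ gives an $L^m$ norm of $O(M^{m+1}X^{-1/2})$. The maximum over the net costs $O(X^{2/m})$, so (19) holds again.

*Summation.* There are $O(\log R)$ blocks for each $R$, and $X\ge R$. Thus $\sum_{R,T}X^{-\delta/2}$ converges. By (19), almost every $a$ satisfies
$$P_T^*\ll R^{d/2}(R^2T)^{-1/2+\delta}$$
for all these $R$ and $T$ simultaneously.

Over a distance $\Delta$, the function $P_T$ changes by $\ll\min(1,\Delta T)P_T^*$. Summing over $T$ and including the ends of the integral, we find
$$\tilde P(E)\ll R^{(d-1)/2+\delta},\qquad\tilde P(E')-\tilde P(E)\ll R^{d/2}(R^2/\Delta)^{-1/2+\delta}\tag{20}$$
for $|E'-E|\le\Delta\le2R$.

The lattice point count is monotone, and the volume changes by $O(1)$ over a distance $3\eta$. Hence
$$\tilde P(E-2\eta)-O(1)\le P(E)\le\tilde P(E+2\eta)+O(1).$$
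Using (20) with $\Delta=R^{2-d}$ gives
$$P(E)=\tilde P(E)+O(R^{d\delta})\qquad(R^2\le E\le6R^2).\tag{21}$$

Finally, let $D\ge C\delta^{-8}$ and $R^2\le E\le4R^2$. Apply (20) and (21) to every $P_J$ in (3) with $|J|\ge\delta D$. The other $P_J$ are trivially $O(R^{\delta D})$. For $\Delta\le E^{1/2}$ we obtain
$$\mathcal R(E)\ll R^{(D-1)/2+\delta}+R^{\delta D},$$
$$\mathcal R(E+\Delta)-\mathcal R(E)\ll R^{D/2}(R^2/\Delta)^{-1/2+\delta}+R^{\delta D}.$$
In the first line the last term is absorbed because $\delta\le1/4$. In the second it is absorbed when $\Delta\ge E^{1-D/2}$. Bounded $E$ is trivial, and letting $A_0$ run through the integers completes the proof of the Theorem. ∎

## IV. Results and Discussion

Consider a box for which the estimates of Section III hold, and write $N=\mathit{DNOS}(E)\asymp E^{D/2}$.

**The exponent is asymptotically optimal.** By (20) and (21), each term of (3) with $|J|<D$ is $o(E^{(D-1)/4})$. By Landau's theorem [5], the term with $|J|=D$ is not. So for all sufficiently large $D$ and almost every box,
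$$\frac{D-1}4\le\limsup_{E\to\infty}\frac{\log|\mathcal R(E)|}{\log E}\le\frac{D-1}4+O(D^{-1/8}).$$
Jarník's bound left a gap of $1/4$ between these exponents in every dimension.

**The error of WNOS is nearly the square root of the error of CNOS.** The surface terms in (2) give $\mathit{CNOS}-\mathit{DNOS}\asymp E^{(D-1)/2}$, to be compared with (4). The relative errors are of order $N^{-1/D}$ for CNOS and $O(N^{-1/2-(1-2\delta)/(2D)})$ for WNOS.

The two bounds also determine which Weyl corrections are significant: $\mathcal R=o(V_J)$ exactly when $|J|\ge D/2$. For even $D$, the terms with $|J|=D/2$ were hidden by Jarník's error term.

**DDOS flattens over very few levels.** Let $\Delta\varepsilon$ be the distance from a level $\varepsilon$ to the next one. Put $n=\Delta E^{D/2-1}$, the order of the expected number of states in $[E,E+\Delta)$. For large $E$, equation (5) reads
$$\frac{\sum_{E\le\varepsilon<E+\Delta}\mathit{DDOS}(\varepsilon)\,\Delta\varepsilon}{\int_E^{E+\Delta}\mathit{WDOS}(\varepsilon)\,d\varepsilon}=1+O\big(n^{-1/2}(N/n)^\delta\big).$$
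The ratio tends to $1$ uniformly over all these windows with $n\ge N^{2\delta}$. Differencing Jarník's bound gives this only for $n\ge N^{1/2+\epsilon}$.

In particular, no level spacing exceeds $O(N^{2\delta})$ mean spacings. Hence $\mathit{DDOS}\gg N^{-2\delta}\,\mathit{CDOS}$ at every level.

### A. Dependence on aspect ratios and dimension

The validity of (4) and (5) is unchanged when the box is rescaled, so it depends only on the aspect ratios. Some aspect ratios must be excluded. A cube has $O(E)$ distinct levels below $E$, so infinitely many of its degeneracies are $\gg E^{D/2-1}$, and (4) fails.

The Theorem requires large $D$. We have not computed $C$, and we obtain no new bound for $D\le3$. The conjectured exponent $(D-1)/4$ in a fixed dimension also remains unproved. Large $D$ does have a physical meaning: (1) also counts the states of $D$ non-interacting particles of different masses in a one-dimensional well. The Theorem then applies to almost every choice of masses.

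### B. Conclusion

For almost every box of large dimension, the cancellation observed in [1] takes place at the square-root rate, up to a small power. This holds at every energy, in windows from width $E^{1/2}$ down to the mean level spacing. The resulting error exponent of WNOS is below Jarník's, and its distance from the optimal exponent tends to zero as the dimension grows.

## References

1. A. Aydin and A. Sisman, *Discrete density of states*, Phys. Lett. A **380**, 1236 (2016); arXiv:1602.05219.
2. F. Götze, *Lattice point problems and values of quadratic forms*, Invent. Math. **157**, 195 (2004).
3. V. Jarník, *Über Gitterpunkte in mehrdimensionalen Ellipsoiden*, Math. Ann. **100**, 699 (1928).
4. W. M. Schmidt, *A metrical theorem in geometry of numbers*, Trans. Amer. Math. Soc. **95**, 516 (1960).
5. E. Landau, *Über die Anzahl der Gitterpunkte in gewissen Bereichen IV*, Nachr. Ges. Wiss. Göttingen, 137 (1924).
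6. F. Götze, *Lattice point problems and the central limit theorem in Euclidean spaces*, Doc. Math., Extra Vol. ICM III, 245 (1998).
7. P. Germain and S. L. Rydin Myerson, *Bounds for spectral projectors on generic tori*, arXiv:2207.02967.
8. S. Hofmann, A. Iosevich and D. Weidinger, *Lattice points inside random ellipsoids*, Michigan Math. J. **52**, 13 (2004).
9. D. Kelmer, *On the mean square of the remainder for the Euclidean lattice point counting problem*, arXiv:1512.06012.
10. J. Marklof, *Limit theorems for theta sums*, Duke Math. J. **97**, 127 (1999).
11. M. Ratner, *Horocycle flows, joinings and rigidity of products*, Ann. of Math. **118**, 277 (1983).
12. E. Lindenstrauss, A. Mohammadi and L. Yang, *Polynomially effective equidistribution for unipotent orbits in products of $\mathrm{SL}_2$ factors*, arXiv:2601.09983.
13. J. M. VanderKam, *Correlations of eigenvalues on multi-dimensional flat tori*, Commun. Math. Phys. **210**, 203 (2000).
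14. D. Kleinbock and G. Margulis, *Bounded orbits of nonquasiunipotent flows on homogeneous spaces*, Amer. Math. Soc. Transl. (2) **171**, 141 (1996), §2.4.
15. M. B. Bekka, *On uniqueness of invariant means*, Proc. Amer. Math. Soc. **126**, 507 (1998).
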